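# Pisot's $d^{\rm th}$ root problem and Hilbert irreducibility for algebraic functions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that an algebraic power series over a finitely generated field of characteristic zero is a rational function as soon as its coefficients lie in a thin set. In particular Pisot's $d^{\rm th}$ root conjecture, proved by Zannier for rational functions, holds for all algebraic functions. It also follows that Hilbert's irreducibility theorem holds, without any exceptional case, along the Taylor coefficients of every irrational algebraic function.

## Introduction

Let $k$ be a field finitely generated over $\mathbf Q$ and let $f=\sum_{n\ge0}b(n)x^n\in k[[x]]$. When $f$ is rational and the $b(n)$ are $d^{\rm th}$ powers in $k$, Zannier [Z1] showed that suitable $d^{\rm th}$ roots of the $b(n)$ are again the coefficients of a rational function, as Pisot had conjectured. Ferretti and Zannier [FZ] extended this to arbitrary monic equations, and the method has since grown into a theory of Hilbert irreducibility over algebraic groups [C], [Z2], [CDJLZ].

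Dimitrov [D, §1.8] asked what survives beyond rational functions. If $f$ is a $G$-function and $P(b(n),Y)=0$ is solvable in $k$ for every $n$, can the solutions be chosen to be the coefficients of a $G$-function? The first case to consider is that of algebraic $f$. The methods just quoted do not apply to it directly. They rest on the fact that a linear recurrence is a function on a cyclic subgroup of an algebraic group, and so is periodic modulo almost all primes. Already the Catalan numbers have neither property.

In this paper we settle the algebraic case. Recall that a set $\Theta\subset k$ is *thin* if there are finitely many absolutely irreducible $P_i\in k[X,Y]$, monic of degree $\ge2$ in $Y$, such that for each $a\in\Theta$ some $P_i(a,Y)$ has a root in $k$. Finite sets, the set of $d^{\rm th}$ powers for $d\ge2$, and the exceptional sets in Hilbert's irreducibility theorem are thin [Se, Ch. 9].

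**Theorem.** *Let $k$ be finitely generated over $\mathbf Q$, and let $f=\sum b(n)x^n\in k[[x]]$ be algebraic over $k(x)$. If $\{b(n):n\ge 0\}$ is a thin subset of $k$, then $f$ is rational.*

**Corollary.** *Let $f=\sum b(n)x^n\in k[[x]]$ be algebraic.*

(a) *If $d\ge2$ and $b(n)$ is a $d^{\rm th}$ power in $k$ for all large $n$, then $f$ is rational, and $b(n)=a(n)^d$ for a rational series $\sum a(n)x^n$ over $\bar k$.*

(b) *If $f$ is irrational and $P\in k[X,Y]$ is irreducible, of positive degree in $Y$, then $P(b(n),Y)$ is irreducible over $k$ for infinitely many $n$.*

(c) *If $k$ is a number field and $P$ is monic in $Y$, then Dimitrov's question has a positive answer for $f$.*

Part (a) follows from the theorem and [Z1], and (b) is immediate. For (c), if $P$ has a factor $Y-r(X)$, we use the fact that Hadamard products of $G$-functions are $G$-functions. Otherwise the $b(n)$ form a thin set, so $f$ is rational and [FZ, Thm. 1.1] applies.

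*Remark* 1. The theorem is special to algebraic functions of one variable in characteristic zero. The diagonal $\sum\binom{2n}n^2x^n$, the algebraic series $\sum\binom{m+n}n^2x^my^n$, and the algebraic series $\sum x^{p^n}$ over $\mathbf F_p$ are irrational and have square coefficients.

*Remark* 2. The theorem applies to each section $\sum b(mn+r)x^n$, so (b) holds in every arithmetic progression on which the section is irrational. We do not prove that the exceptional $n$ in (b) are finite in number. Such finiteness questions belong to the circle of Vojta's conjectures, of which a proof has recently been announced without details (see [T, §1.4]). Nothing of that kind is used here.

*Proof of theorem.* We first describe the plan. Modulo a prime $p$, one can compute $b(n)$ by multiplying matrices attached to the digits of $n$ in base $p$, an idea which goes back to Christol [Ch]. A thin set of $S$-integers misses a residue class modulo suitable primes. By a theorem of Nori, the group generated by the digit matrices then cannot contain certain unipotent elements.

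We compare this group with the Galois group $G$ of a difference equation satisfied by $b(n)$, obtained by the Mellin transform of Loeser and Sabbah [LS]. Frobenius normalizes $G$, and since we are on a curve its elementary divisors are $1$ and $p$. This produces the forbidden unipotent elements, unless $b(n)$ satisfies congruences of Lucas type. In that last case the $b(n)$ contain a linear recurrence modulo $p$, and Zannier's irreducibility theorem for tori gives a contradiction.

Suppose then that $f$ is irrational and that its coefficients form a thin set. We begin with three reductions.

By Eisenstein's theorem the $b(n)$ lie in a finitely generated ring. Take a normal finitely generated $\mathbf Q$-algebra with fraction field $k$ which contains them, as well as the coefficients of the $P_i$ and of the minimal polynomial of $f$. The last polynomial is absolutely irreducible, because $k(x,f)\subset k((x))$. By the Bertini–Noether theorem, some homomorphism from this algebra to a number field preserves the degrees and the absolute irreducibility of all these polynomials. The roots in $k$ of the $P_i(b(n),Y)$ lie in the algebra and specialize too. So we may assume that $k$ is a number field, which we are free to enlarge.

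The $b(n)$ are now $S$-integers. By Siegel's theorem, a curve $P_i=0$ with infinitely many $S$-integral points is parametrized by $\mathbf A^1$ or $\mathbf G_m$. In the second case the parameters of these points are $S$-units for a larger $S$, hence squares in a fixed number field. After enlarging $k$ we thus have $b(n)\in\bigcup_iQ_i(k)$ for all $n$, for finitely many distinct Laurent polynomials $Q_i$, each with a pole at $\infty$ and *with no simple pole*. (A single value $a$ is covered by $Y^2+a$.) Let $m_i\ge0$ be the order of the pole of $Q_i$ at $0$, and put
$$P(X,Y)=\prod_iY^{m_i}\bigl(Q_i(Y)-X\bigr).$$
Let $d$ be a common multiple of the orders of the poles. We may assume that $k$ contains a primitive $d^{\rm th}$ root of unity $\zeta$ and that the roots of $P$ lie in $k((X^{-1/d}))$. Their leading exponents are not integers, so
$$X^{1/d}\mapsto\zeta X^{1/d}\quad\text{fixes no root of }P.\tag{1}$$
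The splitting field of $P$ is regular over $k$. Chebotarev's theorem over finite fields therefore gives:
$$\text{the $b(n)$ miss a residue class modulo every large prime of $k$ of degree one.}\tag{2}$$

Finally, expand $f$ in a basis of $k$ over $\mathbf Q$. Its components $f_i\in\mathbf Q[[x]]$ are algebraic. Let $\mathcal A\subset\overline{\mathbf Q}^*$ be a nonempty finite Galois stable set containing their branch points and poles other than $0,\infty$. For each $m\ge1$ some section $\sum b(mn+r)x^n$ is irrational, and passing to it replaces $\mathcal A$ by $\{\alpha^m:\alpha\in\mathcal A\}$. So, as in [Z1], we may assume that *$\mathcal A$ generates a torsion-free group*.

We now construct the difference equation. Let $C/\mathbf Q$ be the smooth projective curve with function field $\mathbf Q(x,f_1,f_2,\dots)\subset\mathbf Q((x))$. It is geometrically irreducible. Put $\Sigma=x^{-1}(\mathcal A)$, and let $e$ be a common multiple of the ramification indices $e_\eta$ of $x$ at the points $\eta\in C$. Let $R\subset\overline{\mathbf Q}((x))$ be the ring of functions on $C$ regular outside $\Sigma\cup x^{-1}\{0,\infty\}$. We write $u(n)$ for the coefficient of $x^n$ in a series $u$. Put $\theta=x\,d/dx$ and let $\tau$ be multiplication by $x^{-1}$, so that $\tau\theta=(\theta+1)\tau$.

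For $u\in R$ put
$$\delta(u)=\max_{\eta\in\Sigma}\ \max\bigl(0,-\operatorname{ord}_\eta(u)/e_\eta\bigr).$$
If $\delta(u)>0$, then $\delta(\theta u)=\delta(u)+1$. Above $0$ and $\infty$ we expand $u$ in fractional powers of $x$. For real $a\ge0$, let $I_a$ consist of the $u\in R$ whose exponents are $\ge-a$ above $0$ and $<-a$ above $\infty$. Thus $\tau^jI_a=I_{a+j}$, and $I_a$ depends only on $\lfloor ea\rfloor$. An element of $I_a$ with $\delta=0$ is zero, since $x^{\lfloor ea\rfloor}u^e$ then has a zero and no pole. Put
$$W_a=\{u\in I_a:\delta(u)\le1\},\qquad W=W_0,\qquad I=\{u\in R:u\text{ vanishes above }\infty\}.$$
Replacing $f$ by some $\tau^jf$, we assume that $f\in I$. We keep the notation $b(n)=f(n)$ for $n\ge0$.

Filter $I_0$ by the conditions $\delta\le\ell$, for integers $\ell\ge0$. The map induced by $\theta$ from each graded piece to the next is injective, and it is bijective for large $\ell$ by Riemann–Roch. So $I_0$ is free over $\overline{\mathbf Q}[\theta]$. It has a basis $v_1,\dots,v_D$, defined over $\mathbf Q$, which is adapted to the filtration and contains a basis of $W$.

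On $I/I_a$ the operator $\theta$ is diagonalizable with negative eigenvalues. Hence $I_a/(\theta-n)I_a=I/(\theta-n)I$ for all integers $n\ge0$. Put
$$V=I/\theta I=\overline{\mathbf Q}^D,\qquad M=I\otimes_{\overline{\mathbf Q}[\theta]}\overline{\mathbf Q}(\theta).$$
Then $M$ is a difference module under $\tau$. For $u\in I$, let $[u]$ be its class in $V$, and let $u\langle\theta\rangle$ be its coordinate vector in $M$, which is regular at all integers $n\ge0$. We regard $W$ as a subspace of $V$. Let $y$ be the linear form $[u]\mapsto u(0)$ on $V$, and let $A(\theta)$ be the matrix of $\tau$ on $M$. Then $A(n)$ is invertible for $n\ge0$, and
$$[\tau^nu]=N_n\,u\langle n\rangle,\qquad u(n)=y[\tau^nu],\qquad\text{where }N_n=A(0)\cdots A(n-1).\tag{3}$$

The elements $\theta^{-\lceil\delta(v_i)\rceil}v_i$ span a $\tau$-stable lattice in $M$ over the local ring at $\theta=\infty$. The operator $\prod_{\alpha\in\mathcal A}(\tau-\alpha^{-1})$ lowers large values of $\delta$ by one, so it kills the fibre of this lattice. It follows that every subquotient of a tensor construction on $M$ has a $\tau$-stable lattice at infinity, on whose fibre the eigenvalues of $\tau$ lie in the group generated by $\mathcal A$.

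We use the following facts from [vdPS, Ch. 1 and Prop. 4.1]. The entries of the sequence $N_n$ and the inverse of its determinant generate a Picard–Vessiot ring for $M$. Its spectrum is a torsor over $\overline{\mathbf Q}(z)$ under an algebraic group $G\subset GL(V)$, acting by left multiplication. Representations of $G$ correspond to subquotients of tensor constructions on $M$. If $G$ is connected, the torsor has a rational point. If it is not, one of these subquotients has rank one, with $\tau$ acting on a generator by a root of unity $\ne1$.

The last possibility is excluded by the lattice at infinity, so $G$ is connected. Let $\Xi\subset\mathbf A^1\times GL_D$ be the closure of the torsor. It is irreducible, and its fibre over a large integer $n$ is $GN_n$. The map $(z,N)\mapsto(z+1,NA(z))$ extends this to all $n\ge0$. Thus the points $(n,N_n)$, $n\ge0$, are Zariski dense in $\Xi$, and the fibre over $0$ is $G$. If $U\subset V$ is a $G$-submodule, an element $u\in I$ lies in the corresponding submodule of $M$ if and only if $[\tau^nu]\in U$ for all $n\ge0$.

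**Lemma 1.** *The form $y$ vanishes on no nonzero submodule of $V$. The classes $[u]$ such that $u\,dx/x$ has no residues on $\Sigma$ form a semisimple submodule $V^0$, and $V/V^0$ is a sum of characters.*

*Proof.* If $y$ vanishes on $U$, then by (3) every $u\in I_0$ in the corresponding submodule has all its coefficients zero. Hence $U=0$.

Let $R^0$ consist of the $u\in R$ such that no $x^nu\,dx$ has a residue on $\Sigma$. The local expansions show that $R^0$ is the middle extension to $\mathbf G_m$ of the connection $R$ (see [K, §2.9]), and that $R/R^0$ is a direct sum of $|\Sigma|$ delta modules. The connection has finite monodromy, so $R^0$ is a semisimple $\mathcal D$-module. Tensoring with $\overline{\mathbf Q}(\theta)$ turns simple $\mathcal D$-modules into simple or zero difference modules, and delta modules into modules of rank one. The subspace of $V$ attached to $R^0$ has codimension $|\Sigma|$ and is killed by the residues. These are linearly independent on $V$, so the subspace is $V^0$. $\square$

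Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $G$, and let $V'\supset V^0$ be the subspace killed by $\mathfrak u$. It is semisimple. We denote its isotypic components by $V_\lambda$, and the corresponding submodules of $M$ by $M_\lambda$.

Next we bring in Frobenius. Let $p$ be a large prime, given with an embedding $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p$, and let $O$ be the ring of Witt vectors of $\overline{\mathbf F}_p$. We extend scalars to $O[1/p]$ without mention, and call a function *integral* if its coefficients lie in $O$. The cover $x$ and the curve with its marked points have good reduction, so congruences between integral functions can be tested on coefficients. By Riemann–Roch, the formation of the spaces $\{u\in I_a:\delta(u)\le\ell\}$ commutes with reduction modulo powers of $p$.

Let $\sigma$ be the substitution $x\mapsto x^p$, and define $\psi$ by $(\psi u)(n)=u(pn)$. The integral elements of $R$ form an étale $O[x]$-algebra defined over $\mathbf Z_p$. Its $p$-adic completion $\hat R$ is therefore stable under $\sigma$, and $\hat R=\bigoplus_{0\le i<p}x^i\sigma\hat R$. So $\psi$ also preserves $\hat R$, and
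$$\psi\sigma=1,\qquad\psi\theta=p\theta\psi,\qquad\psi\tau^p=\tau\psi .$$
The estimates below are of the kind used in [Ke].

**Lemma 2.** *Let $u\in I_a$ be integral.*

(i) *If $\delta(u)\le p/e$, then for every $\ell\ge1$ the function $\psi u$ is congruent modulo $p^\ell$ to an element of $I_{a/p}$ with $\delta\le\ell$.*

(ii) *Let $p$ be large in terms of a constant $c\ge1$. Suppose that $\delta(u)\le c$ and $\psi u\equiv\theta g\pmod{p^2}$, with $g\in I_{a/p}$ integral and $\delta(g)\le c$. Then $u\equiv\theta h\pmod p$ with $h\in I_a$ and $\delta(h)\le c$. In particular, the reduction of $u$ is not a nonzero element of $W_a$.*

*Proof.* Above $0$ and $\infty$ the map $\sigma$ permutes the branches and multiplies exponents by $p$. At $\eta\in\Sigma$ take the parameter $\varpi=(x-\alpha)^{1/e_\eta}$, where $\alpha=x(\eta)$. The expansion of $\sigma g$ at $\eta$ comes from that of $g$ at the Frobenius image $\eta'$ of $\eta$ by the substitution
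$$\varpi'\mapsto(x^p-\alpha')^{1/e_\eta}=\varpi^p\bigl(1+p\,r(x)\varpi^{-pe_\eta}\bigr)^{1/e_\eta},\qquad r\in O[x].$$
Hence $\delta(\sigma g)=p\,\delta(g)$ modulo $p$, and $\delta(\sigma g)\le p(\delta(g)+\ell-1)$ modulo $p^\ell$.

(i) By Hermite interpolation there is $\pi\in\mathbf Z_p[z]$, of degree $<\ell p$, whose values on $\mathbf Z$ agree modulo $p^\ell$ with the indicator function of $p\mathbf Z$. Then $\sigma\psi u\equiv\pi(\theta)u\pmod{p^\ell}$. This gives the assertion on exponents, and shows that $\delta(\sigma\psi u)<p(\ell+1/e)$ modulo $p^\ell$. By induction on $\ell$, write $\psi u\equiv\sum_{i<\ell}p^ig_i$ with $\delta(g_i)\le i+1$ for $i<\ell-1$. For these $i$ we have $\delta(p^i\sigma g_i)\le p\ell$ modulo $p^\ell$. So $\delta(g_{\ell-1})<\ell+1/e$ modulo $p$, and this means $\delta(g_{\ell-1})\le\ell$.

(ii) By (i), $\delta(\theta g)\le1$ modulo $p$. So the reduction of $g$ has no pole on $\Sigma$, and is zero. Then $u'=u-\theta\sigma(g/p)$ satisfies $\psi u'\equiv0\pmod{p^2}$. Choose $\rho\in\mathbf Z_p[z]$ of degree $<2p$ with $n\rho(n)\equiv1\pmod{p^2}$ for $p\nmid n$. We get $u'\equiv\theta\rho(\theta)u'$. Hence $u\equiv\theta h\pmod{p^2}$, with $h\in I_a$ and $\delta(h)=O_c(p)$.

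Now compare local expansions in $u\,dx/x\equiv dh$. For $i>ce_\eta$, the coefficient $h_i$ of $\varpi^{-i}$ in $h$ satisfies $ih_i\equiv0\pmod{p^2}$. Only indices $i<p^2$ occur, so $p$ divides $h_i$. This proves the first assertion. If moreover $\delta(u)\le1$ modulo $p$, then the reduction of $h$ has no pole on $\Sigma$, so $h$ and $u$ vanish modulo $p$. $\square$

For a fixed $u\in I$ and large $p$, the same proof gives (i) with $I_0$ in place of $I_{a/p}$.

The map $u\mapsto u\,dx/x$ identifies $V$ with the first de Rham cohomology of $C\setminus(\Sigma\cup x^{-1}(0))$ relative to $x^{-1}(\infty)$. It can equally be computed with overconvergent functions, and $p\sigma$ induces on it the Monsky–Washnitzer Frobenius [vdP], [BC]. So $\psi$ induces an operator $\varphi$ on $V$, defined over $\mathbf Q_p$ and equal to $p$ times the inverse of Frobenius.

Reduce the poles of an integral element of $I_0$ with $\delta\le\ell$ step by step. This shows that its coordinates are polynomials of degree $<\ell$, whose denominators have valuation $O(\ell/p)$. By Lemma 2(i), the coordinates of the $\psi v_i$ therefore form a matrix $\Phi(z)$ of power series over $\mathbf Z_p$. Modulo $p^\ell$ it is a polynomial of degree $<\ell$, once $p$ is large in terms of $\ell$. For the same reason, the classes of the functions $\psi u$ occurring below can be computed modulo a fixed power of $p$ from the truncations given by Lemma 2(i). For $m\ge0$ we have
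$$\varphi[\tau^{pm}u]=[\tau^m\psi u],\qquad\varphi N_{pm}=N_m\Phi(m).\tag{4}$$

**Lemma 3.** *For large $p$ the following hold.*

(i) *For $0\le j<2p$, both $\varphi N_j$ and $p(\varphi N_j)^{-1}$ are integral.*

(ii) *The reduction $\bar\varphi$ has image $W$, satisfies $y\bar\varphi=y$, and induces a bijection of $V/V^0$.*

(iii) *The characteristic polynomial of $\varphi$ has integer coefficients of size $p^{O(1)}$. If $p$ splits completely in a certain fixed number field, its roots generate a torsion-free group.*

*Proof.* (i) The columns $[\psi\tau^jv_i]$ of $\varphi N_j$ are integral. Let $u=\sum c_iv_i$ with $c_i\in O$, and suppose that $[\psi\tau^ju]\equiv0\pmod{p^2}$. Since $I_{j/p}/\theta I_{j/p}=V$, Lemma 2(ii) applies to $\tau^ju$. It gives $u\equiv(\theta-j)h\pmod p$ with $h\in I_0$ and $\delta(h)$ bounded. As the $v_i$ are a basis, $p$ divides every $c_i$. So the elementary divisors of $\varphi N_j$ are $1$ or $p$.

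(ii) The image lies in $W$ by Lemma 2(i). Conversely, work modulo $p$ and let $g\in W$. On forms $u\,dx/x$ the map $\psi$ is the linearized Cartier operator. It sends $\sigma(g)\,dx/x$ to a form with simple poles. Hence at the points of $\Sigma$ the form $\sigma(g)\,dx/x$ is locally exact up to a simple pole. By Riemann–Roch there is $h\in I_0$ such that $\delta(\sigma g-\theta h)$ is bounded independently of $p$, and then $\bar\varphi[\sigma g-\theta h]=g$. The Cartier operator permutes the residues, which gives the assertion on $V/V^0$. Finally $(\psi u)(0)=u(0)$.

(iii) The eigenvalues are those of Frobenius on the Jacobian of $C$, together with the eigenvalues of permutations of the marked points, some multiplied by $p$. Suppose that the marked points and the $3$-torsion of the Jacobian are rational over $\mathbf F_p$, and that $p\equiv1\pmod3$. Then all the eigenvalues are $\equiv1\pmod3$. We conclude by the classical remark, due to Serre, that a root of unity $\equiv1\pmod3$ is trivial. $\square$

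It is convenient to let $p$ tend to infinity. Take a sequence of primes $p\to\infty$, with their embeddings, and a nonprincipal ultrafilter. We call these data a *limit*. Let $\mathbf K\supset\mathbf K_0$ be the ultraproducts of the fields $\overline{\mathbf F}_p\supset\mathbf F_p$. The inverse limit over $\ell$ of the ultraproducts of the rings $O/p^\ell$ is a complete discrete valuation ring containing $\overline{\mathbf Q}$. We identify it with $\mathbf K[[t]]$, where $t$ is the class of $p$. A sequence of $p$-adic numbers with valuations bounded below defines an element of $\mathbf K((t))$. We keep the notations $\varphi,\bar\varphi,\Phi$ for the objects so obtained. The entries of $\Phi$ now lie in $\mathbf K[z][[t]]$.

We call a limit *split* if $\overline{\mathbf Q}\subset\mathbf K_0$. Split limits exist: take primes which split completely in larger and larger number fields. A property which holds for almost all $p$ in every limit holds for all large $p$. A property which holds for almost all $p$ in every split limit holds at all large primes of degree one of some number field. Indeed, in either case counterexamples would provide a limit in which it fails.

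**Lemma 4.** *In every limit $\varphi$ normalizes $G$. In a split limit it lies in the identity component of the normalizer.*

*Proof.* Let $Q(z,N)$ be a polynomial vanishing on $\Xi$. Since $(pm,N_{pm})\in\Xi$, formula (4) shows that $Q(tz,\varphi^{-1}N\Phi(z))$ vanishes at every point $(m,N_m)$. The coefficient of each power of $t$ in this expression is a polynomial in $z,N$ over $\mathbf K$, so it vanishes on $\Xi$. Evaluating at $(0,g)$ with $g\in G$, and using $\Phi(0)=\varphi$, we get $\varphi^{-1}g\varphi\in G$.

Fix a monomial and an integer $m>1$. The condition that this monomial in the eigenvalues, taken in some order, be a primitive $m^{\rm th}$ root of unity is the vanishing of an integer polynomial in the coefficients of the characteristic polynomial. In a split limit, Lemma 3(iii) shows that the value of this polynomial is almost always a nonzero integer of size $p^{O(1)}$. So it is nonzero in $\mathbf K[[t]]$. The eigenvalues of $\varphi$ thus still generate a torsion-free group, and the Zariski closure of $\varphi^{\mathbf Z}$ is connected. $\square$

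In particular $\varphi$ preserves $V'$ and permutes its isotypic components, say $\varphi V_\lambda=V_{\lambda'}$. In a split limit $\lambda'=\lambda$. Let $0\le a<1$ and $0\le j<p$, and let $u\in I_a\cap M_\lambda$ be integral, with $\delta(u)$ below a fixed bound. By (4), in the limit all the classes $[\tau^m\psi\tau^ju]$ lie in $V_{\lambda'}$. Reducing modulo $t$, we find that
$$\psi\tau^ju\ \text{ lies, modulo $p$, in }\ W_{(a+j)/p}\cap M_{\lambda'}.\tag{5}$$
Hence for *every* large $p$ there is a permutation $\lambda\mapsto\lambda'$ such that (5) holds for all these $a,j,u$.

Let $\mathcal N$ be the identity component of the normalizer, in $GL(V')$, of the image of $G$. It is reductive, and is the product of this image and its centralizer. Suppose that $\phi\in\mathcal N(\mathbf K((t)))$ and that $\phi$ and $t\phi^{-1}$ are integral. The Cartan decomposition gives
$$\phi=\kappa_1\,\mu(t)\,\kappa_2,\qquad\kappa_1,\kappa_2\in\mathcal N(\mathbf K[[t]]),\tag{6}$$
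where $\mu$ is a cocharacter of $\mathcal N$ whose weights on $V'$ lie in $\{0,1\}$.

**Lemma 5.** *The elements of $\mathfrak u$, and the root vectors of a Levi subgroup of $G$, have square zero on $V$.*

*Proof.* For $\mathfrak u$ this follows from Lemma 1. Let $\mathfrak s$ be a nonabelian simple ideal of $\operatorname{Lie}(G)/\mathfrak u$. It suffices to find $\phi$ as in (6) such that $\mu$ acts nontrivially on $\mathfrak s$. Indeed, every root vector of $\mathfrak s$ is then conjugate to one of nonzero weight for $\mu$, and so has square zero on $V'$. As a module for the Levi subgroup, $V$ is the sum of $V'$ and of characters.

Let $B(z)$ be a rational section of $\Xi\to\mathbf A^1$. Then $B(z)A(z)B(z+1)^{-1}$ takes values in $G$. Let $\tilde A(z)$ be its action on $\mathfrak s$. The difference module attached to $\mathfrak s$ is given by $(\tau v)(z)=\tilde A(z)v(z+1)$, and it is irreducible of rank $>1$. Put
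$$J_m(z)=\tilde A(z-m)\cdots\tilde A(z+m-1).$$

Suppose that at each $z_0\in\overline{\mathbf Q}$ the matrix $J_m$ is regular and invertible for all large $m$. Let $L_{z_0}$ be the image of the standard lattice at $z_0$ under $\tilde A(z)\cdots\tilde A(z+m-1)$, for large $m$. These lattices are standard for all but finitely many $z_0$, and $\tau L_{z_0+1}=L_{z_0}$. Let $L_\infty$ be a $\tau$-stable lattice at infinity. For large $n$, the vectors lying in $z^nL_\infty$ and in all the $L_{z_0}$ form a nonzero finite-dimensional space stable under $\tau$. An eigenvector in it contradicts irreducibility.

So we can fix $z_0$ and $m$ such that $J_m$ or $J_m^{-1}$ has a pole at $z_0$, while $B$ is regular and invertible at $z_0\pm m$. In a split limit, choose integers $j\in[p/2,3p/2)$ with $j\equiv z_0\pmod p$, and put $g_\pm=N_{j\pm m}B(j\pm m)^{-1}\in G$. By Lemmas 3(i) and 4, both $\varphi g_+$ and $\varphi g_-$ have a decomposition (6) on $V'$. If both cocharacters were trivial on $\mathfrak s$, then $g_-^{-1}g_+$ would act on $\mathfrak s$ by a matrix invertible over $\mathbf K[[t]]$. But it acts by $J_m(j)$, and $j-z_0$ has positive finite valuation. $\square$

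**Lemma 6.** *In a split limit, put $Z=\ker\bar\varphi$ and let $G_Z$ be its stabilizer in $G$.*

(i) *The group $G_Z$ is parabolic, and $g_0W\cap Z=0$ for some $g_0\in G(\mathbf K)$.*

(ii) *Write $V_\lambda=U\otimes U'$, with $U$ irreducible and $G$ acting trivially on $U'$. Then $Z\cap V_\lambda=Z_U\otimes U'$, where $U/Z_U$ is an irreducible $G_Z$-module. Moreover $W\cap V_\lambda=\bar\varphi V_\lambda$.*

*Proof.* By Lemma 3(ii), $\bar\varphi$ is bijective on $V/V'$. Hence $Z\subset V'$ and $W\cap V'=\bar\varphi V'$. Since $\bar\varphi$ preserves each $V_\lambda$, the last assertion follows.

Apply (6) to $\varphi$, and let $V'_0,V'_1$ be the weight spaces of $\mu$. Then $W\cap V'=\bar\kappa_1V'_0$ and $Z=\bar\kappa_2^{-1}V'_1$. As $y$ kills $Z$, neither $Z$ nor $V'_1$ contains a nonzero $G$-submodule.

On $U\otimes U'$ the derivative of $\mu$ has the form $h\otimes1+1\otimes h'$, and it has at most two eigenvalues. If $h'$ were not scalar, then $h$ would be scalar and $V'_1$ would contain a submodule. So $h'$ is scalar, and $V'_0,V'_1$ are stable under the centralizer of $G$. We may therefore replace $\bar\kappa_1,\bar\kappa_2$ in the two formulas above by elements $g_1,g_2$ of $G$, and take $g_0=g_2^{-1}g_1^{-1}$.

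Finally, the stabilizer of $V'_1$ contains the parabolic subgroup defined by $\mu$. The lowest weight space of $\mu$ in an irreducible representation is irreducible under the Levi factor of this subgroup. This gives the remaining assertions. $\square$

For $0\le j<p/e$, the map $\psi\tau^j$ sends $W(\mathbf F_p)$ to itself, by Lemma 2(i). Let $\Gamma_p$ be the group generated by those of these maps which are invertible. Being finite, it is also the semigroup which they generate. In a split limit, let $\Gamma$ be the ultraproduct of the $\Gamma_p$, and let $H$ be its Zariski closure in $GL(W)$.

**Lemma 7.** *Every unipotent element of $H(\mathbf K_0)$ lies in $\Gamma$.*

*Proof.* We use the following theorem of Nori [N, Thm. B]. Let $p$ be large in terms of $n$, and take a subgroup of $GL_n(\mathbf F_p)$. Then this subgroup contains all the unipotent $\mathbf F_p$-points of the algebraic group generated by the one-parameter groups through its unipotent elements.

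Let $H^+$ be generated by the one-parameter groups through the unipotent elements of $\Gamma$. It is a closed normal subgroup of $H$, hence the kernel of a representation of $H$ over $\mathbf K_0$. For almost all $p$ this representation induces one of $\Gamma_p$, which kills the unipotent elements. Its image has order prime to $p$, so by Jordan's theorem it has a diagonalizable subgroup of bounded index. The identity component of $H/H^+$ is therefore a torus, and $H^+$ contains every unipotent element of $H$. Such an element is a finite product of points of the one-parameter groups. So Nori's theorem applies to it for almost all $p$. $\square$

We can now make use of (2). The vectors $[\tau^jf]$, $j\ge0$, span a subspace $E\subset V$, which is $G$-stable because the points $(j,N_j)$ are dense in $\Xi$.

*Claim.* *We have $E=\bigoplus_{\lambda\in\Lambda}V_\lambda$ for a set $\Lambda$ of isotypic components, each of them irreducible. For $\lambda\in\Lambda$, the space $W\cap M_\lambda$ is spanned by a single series $w_\lambda$, with $w_\lambda(0)=1$. Let $a_\lambda(j)$ be the value of $y$ on the $\lambda$-component of $[\tau^jf]$. After enlarging $k$, for any fixed $j,i_1,\dots,i_s\ge0$ and all large primes $\mathfrak p\mid p$ of $k$ of degree one, we have*
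$$b(j+i_1p+\dots+i_sp^s)\equiv\sum_{\lambda\in\Lambda}a_\lambda(j)\,w_\lambda(i_1)\cdots w_\lambda(i_s)\pmod{\mathfrak p}.\tag{7}$$

To prove this, take a split limit and consider the map $(z,N)\mapsto\bar\varphi N|_W$ from $\Xi$ to $\operatorname{End}(W)$. By Lemma 6 its value at $(0,g_0)$ is invertible. Its value at $(j,N_j)$ is $\psi\tau^j$. By density, all its invertible values lie in $H$. Compare the values at $(0,gg_0)$ and at $(0,g_0)$, for $g\in G_Z$. We see that $H$ contains the image of $G_Z$, acting on $W$ through the isomorphism $\bar\varphi:V/Z\to W$.

The group $G$ is split over $\mathbf K_0$, and $G_Z$ is a parabolic subgroup defined over $\mathbf K_0$. So $\operatorname{Lie}(G_Z)$ is spanned by $\mathfrak u$, a Cartan subalgebra of a Levi subgroup, and root vectors, all defined over $\mathbf K_0$. Let $\xi$ be one of these root vectors, or an element of $\mathfrak u(\mathbf K_0)$. By Lemma 5, $1+c\xi\in G_Z$ for every $c\in\mathbf K_0$. By Lemma 7, its action on $W$ belongs to $\Gamma$.

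For $\gamma\in\Gamma_p$, the number $y(\gamma\psi\tau^jf)$ is the reduction of some $b(n)$. In the limit these numbers include
$$y[\tau^jf]+c\,y\bigl(\xi[\tau^jf]\bigr)\qquad\text{for all }c\in\mathbf K_0 .$$
By (2) they do not exhaust $\mathbf K_0$. Hence $y(\xi E)=0$.

Taking $\xi\in\mathfrak u$, we find that $y$ kills the submodule $\mathfrak uE$, so $E\subset V'$ by Lemma 1. Let $U\subset E$ be irreducible, lying in $V_\lambda\cong U\otimes U'$. Then $y$ defines a nonzero vector in the dual of the irreducible $G_Z$-module $U/Z_U$, and this vector is killed by all the root vectors of $G_Z$. So $\dim U/Z_U=1$. The restriction of $y$ to $U\otimes U'$ is then a product of two linear forms, and Lemma 1 forces $\dim U'=1$. Thus $V_\lambda=U$.

By Lemma 6, $W\cap V_\lambda=\bar\varphi V_\lambda$ is a line. Since $y\bar\varphi=y$, it is spanned by an element $w_\lambda$ with $w_\lambda(0)=1$, and
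$$\bar\varphi v=y(v)\,w_\lambda\qquad(v\in V_\lambda).\tag{8}$$
Applying (5) with $j=0$ to an element $u\in I_0\cap M_\lambda$ with $u(0)=1$, we see that $w_\lambda\in M_\lambda$.

The $V_\lambda$ and $w_\lambda$ are defined over $\overline{\mathbf Q}$ and do not depend on the limit. So we may enlarge $k$ in such a way that they are defined over $k$ and (8) holds at all large primes of degree one. Then
$$\psi\tau^jf\equiv\sum_\lambda a_\lambda(j)w_\lambda,\qquad\psi\tau^iw_\lambda\equiv w_\lambda(i)w_\lambda\pmod{\mathfrak p},$$
and (7) follows by iteration. The claim is proved, and $k$ is fixed from now on.

Say that $\lambda\in\Lambda$ has *infinite type* if infinitely many primes divide some nonzero coefficient of $w_\lambda$, and *finite type* otherwise. A theorem of Bézivin [B] states that a $D$-finite series whose nonzero coefficients lie in a finitely generated multiplicative group is rational. So $w_\lambda$ is rational when $\lambda$ has finite type.

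If every $\lambda$ had finite type, then $q(\theta)f$ would be rational for some polynomial $q\ne0$, because $w_\lambda$ generates $M_\lambda$. The difference between $f$ and its normalized trace to $\overline{\mathbf Q}(x)$ would be killed by $q(\theta)$, and so would be a Laurent polynomial. Since $f$ is irrational, *some $\lambda$ has infinite type*.

**Lemma 8.** *If $\lambda$ has infinite type, there are infinitely many primes $\mathfrak q$ of $k$ at which some coefficient of $w_\lambda$ has valuation exactly one.*

*Proof.* Let $\mathfrak q$ be a large prime, of any degree, dividing some $w_\lambda(n)$. Choose $p$ and the embedding so as to induce $\mathfrak q$. Let $j_1,j_2,\dots$ be the digits of $n$ in base $p$, from the lowest one on, followed by zeros. Put $u_0=w_\lambda$ and $u_s=\psi\tau^{j_s}u_{s-1}$. Then $u_s(m)=w_\lambda(n_s+p^sm)$, where $n_s$ is the least residue of $n$ modulo $p^s$.

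Put $a_s=n_s/p^s$. By Lemma 2(i) and induction, $u_s$ is congruent modulo $p^2$ to an element of $I_{a_s}$ with $\delta\le2$. By (5), its reduction modulo $p$ lies in $W_{a_s}\cap M_{\lambda_s}$, where $\lambda_s$ is the image of $\lambda$ under the $s^{\rm th}$ power of a permutation. Take $s$ large with $\lambda_s=\lambda$. Then $n_s=n$ and $W_{a_s}=W$, so
$$u_s\equiv u_s(0)\,w_\lambda=w_\lambda(n)\,w_\lambda\equiv0\pmod p .$$
Now let $s\ge1$ be the first index with $u_s\equiv0\pmod p$. Lemma 2(ii), applied to the truncation of $\tau^{j_s}u_{s-1}$ modulo $p^2$, shows that $u_s\not\equiv0\pmod{p^2}$. $\square$

It remains to extract a linear recurrence from (7). The sequences $w_\lambda(n)$ and $a_\lambda(n)$ are the values at $(n,N_n)$ of nonzero rational functions on the irreducible variety $\Xi$. So we can fix $j$ with $a_\lambda(j)\ne0$ for all $\lambda$. The $w_\lambda$ are pairwise nonproportional, and $k$ contains only finitely many roots of unity. Hence for any two distinct indices there is an $i$ such that the vector $\mathbf w(i)=(w_\lambda(i))_\lambda$ has no zero entry, and the ratio of the two given entries is not a root of unity.

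Choose $\lambda_0$ of infinite type, and a prime $\mathfrak q_0$ dividing a nonzero coefficient $w_{\lambda_0}(i_0)$. Take $\mathfrak q_0$ so large that all the $w_\lambda$ are integral at $\mathfrak q_0$, and that the nonzero coefficients of those of finite type are units there. Put $\Lambda_0=\{\lambda:w_\lambda(i_0)\ne0\}$. Multiply $\mathbf w(i_0)$, entry by entry, by suitable positive powers of the vectors just found, and raise the product to a suitable power. We obtain a vector $(\beta_\lambda)$ which vanishes outside $\Lambda_0$, and whose entries on $\Lambda_0$ are distinct and generate a torsion-free group.

Write $\beta_\lambda=\gamma^{\mathbf m_\lambda}$ for $\lambda\in\Lambda_0$, where $\gamma=(\gamma_1,\dots,\gamma_r)$ is a basis of this group and $\mathbf m_\lambda\in\mathbf Z^r$. The linear form $\mathbf m\mapsto\operatorname{ord}_{\mathfrak q_0}\gamma^{\mathbf m}$ is positive at $\mathbf m_{\lambda_0}$, and vanishes at $\mathbf m_\lambda$ when $\lambda$ has finite type. Perturbing and rescaling it, we find $\nu\in\mathbf Z^r$ such that $\nu\cdot\mathbf m_\lambda$ attains a positive maximum at a single index $\lambda_1$, of infinite type. By Lemma 8 we can choose $i$ so that $c=a_{\lambda_1}(j)w_{\lambda_1}(i)$ has valuation one at some prime of $k$. Put
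$$F(T)=\sum_{\lambda\in\Lambda_0}a_\lambda(j)\,w_\lambda(i)\,T^{\mathbf m_\lambda},\qquad T=(T_1,\dots,T_r).$$
By (7), each $F(\gamma^n)$ with $n\ge1$ is congruent to a coefficient of $f$ modulo every large prime of degree one. Therefore
$$P(F(\gamma^n),Y)\ \text{ has a root modulo every large prime of $k$ of degree one.}\tag{9}$$

For a positive multiple $m$ of $d$, let $L_m$ be the splitting field of $P(F(T^m),Y)$ over $k(T)$. Its Galois group contains an element which fixes no root. To see this, substitute $T_h=s^{-\nu_h}$ for $1\le h\le r$, where $s$ is a variable. Then $F(T^m)$ becomes
$$c\,s^{-m\,\nu\cdot\mathbf m_{\lambda_1}}\bigl(1+O(s)\bigr),$$
which has a $d^{\rm th}$ root in $c^{1/d}k((s))$. Since $c$ has valuation one at some prime, there is an automorphism of $k(c^{1/d})((s))$ over $k((s))$ which multiplies $c^{1/d}$ by $\zeta$. By (1) it fixes no root of the specialized polynomial, whose Galois group embeds in that of $L_m$.

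Choose $m$ so that the degree of $L_m\overline{\mathbf Q}$ over $\overline{\mathbf Q}(T)$ is minimal. Then $L_m$ defines, over its field of constants, a cover of $\mathbf G_m^r$ whose pull-back by every power map is geometrically irreducible. Zannier's theorem [Z2, Thm. 1] states that such a cover has irreducible fibres over a coset of finite index in any Zariski dense cyclic group of rational points.

We apply it to the group generated by $\gamma$. For some $n\ge1$, the polynomial $P(F(\gamma^{mn}),Y)$ is then separable, with Galois group $\operatorname{Gal}(L_m/k(T))$ over $k$. By Chebotarev's theorem it has no root modulo infinitely many primes of degree one. This contradicts (9), and the theorem is proved. $\square$
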